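\documentclass[11pt]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand\abs[1]{\lvert #1\rvert}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{CLAIM}{Claim}
\theoremstyle{remark}
\newtheorem{RRULE}{Reduction Rule}
\newenvironment{proofofclaim}{\noindent\textsc{Proof of the Claim:}}{\hfill$\Diamond$\medskip}

\newcommand\F{\mathbb{F}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cS{\mathcal{S}}
\newcommand\rank{\operatorname{rank}}
\newcommand\type{\operatorname{type}}
\newcommand\YES{\textsc{Yes}}
\newcommand\NO{\textsc{No}}
\newcommand\vmd{\textsc{$\cF$-Vertex-Minor Deletion}}
\newcommand\cvd{\textsc{$\cC$-Vertex Deletion}}

\begin{document}
\title[A fixed-parameter algorithm for vertex-minor deletion]{A fixed-parameter algorithm for\\ vertex-minor-free vertex deletion}
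\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{vertex-minor} of a graph is obtained from it by local complementations and vertex deletions. For a finite set $\cF$ of graphs, the task in \vmd\ is to delete at most $k$ vertices from a given graph so that no member of $\cF$ remains as a vertex-minor. This problem is the dense counterpart of hitting forbidden minors, and it includes deletion to distance-hereditary graphs and to graphs of bounded rank-width. The known general method applies only if $\cF$ contains a circle graph, because only then do the target graphs have bounded rank-width.

We give a randomized fixed-parameter algorithm for every finite set $\cF$. It follows from a meta-theorem whose structural hypothesis concerns solutions of size one only. Vertex deletion to a hereditary CMSO-definable class has a randomized fixed-parameter algorithm provided that, in every graph outside the class, the vertices that form a solution on their own include no large well-linked set. Under this hypothesis, every graph has an induced subgraph with the same minimal solutions of size at most $k$ whose rank-width is bounded in terms of $k$.
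\end{abstract}
\maketitle

\section{Introduction}

For a class $\cC$ of graphs, \cvd\ is the problem of moving a given graph into $\cC$ by deleting at most $k$ vertices. It is NP-hard for every non-trivial hereditary class~\cite{LY}, and a basic task of parameterized complexity is to determine when it can be solved in time $f(k)n^{\mathcal{O}(1)}$. Efficient recognition of $\cC$ is not enough, since the problem is W[2]-hard for wheel-free graphs~\cite{Lok} and for perfect graphs~\cite{HHJKV}.

The broadest positive results cover an entire containment relation. The problem is fixed-parameter tractable if $\cC$ is defined by finitely many forbidden induced subgraphs~\cite{Cai}, minors~\cite{RS13,RS20}, or topological minors~\cite{FLPSZ}. If one of the forbidden minors is planar, then there is even a polynomial kernel~\cite{FLMS}. Classes that exclude a minor or a topological minor are sparse, however.

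For dense graphs, the roles of tree-width and minors are played by \emph{rank-width}~\cite{OS} and \emph{vertex-minors}~\cite{Oum05}. This leads to the following problem, for a fixed finite set $\cF$ of graphs.

\vskip 0.2cm
\noindent
\fbox{\parbox{0.97\textwidth}{
\vmd\\
\textbf{Input :} A graph $G$ and an integer $k$ \\
\textbf{Parameter :} $k$ \\
\textbf{Question :} Is there a set $S$ of at most $k$ vertices such that no vertex-minor of $G-S$ is isomorphic to a graph in $\cF$?}}
\vskip 0.2cm

For $\cF=\{C_5\}$, the target graphs are the distance-hereditary graphs. In this case Eiben, Ganian, and Kwon~\cite{EGK} found a single-exponential algorithm, and Kim and Kwon~\cite{KK} found a polynomial kernel. Deletion to any fixed rank-width is also fixed-parameter tractable~\cite{KKKP}. More generally, suppose that $\cF$ contains a circle graph. By the grid theorem of Geelen, Kwon, McCarty, and Wollan~\cite{GKMW}, every \YES-instance then has rank-width at most $k+\mathcal{O}(1)$, and the problem can be solved by model checking~\cite{CMR00,CO}. If $\cF$ contains no circle graph, then this method fails, because circle graphs have unbounded rank-width.

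The argument that handles arbitrary forbidden minors does not carry over either. It rests on the fact that the \YES-instances for a fixed $k$ form a minor-closed class. The analogue for vertex-minors is false already for $\cF=\{K_2\}$. One deletion makes a star edgeless, whereas a local complementation at its center gives a complete graph, which needs $n-1$ deletions. Thus a well-quasi-ordering theorem together with a vertex-minor test would not settle the problem as it does for minors.

\subsection*{Our Contribution}

We remove the restriction on $\cF$.

\begin{THM}\label{thm:main}
For every finite set $\cF$ of graphs, there are a function $f$ and a constant $c$ such that \vmd\ can be solved in time $f(k)n^c$ by a randomized algorithm with error probability at most $\frac13$.
\end{THM}

We derive this from a criterion that does not mention vertex-minors. Let $\cC$ be a hereditary class. An \emph{apex} of a graph $G\notin\cC$ is a vertex $v$ with $G-v\in\cC$. A vertex set $W$ is \emph{well-linked} if every vertex set $Z$ has cut-rank at least $\min\{\abs{W\cap Z},\abs{W\setminus Z}\}$. We call $\cC$ \emph{tame} if there is a positive integer $w$ such that no graph outside $\cC$ has a well-linked set of $w$ apexes.

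\begin{THM}\label{thm:meta}
For every tame CMSO-definable hereditary class $\cC$, there are a function $f$ and a constant $c$ such that \cvd\ can be solved in time $f(k)n^c$ by a randomized algorithm with error probability at most $\frac13$.
\end{THM}

Here CMSO is counting monadic second-order logic, with quantification over vertices and vertex sets. Theorem~\ref{thm:meta} also covers finitely many forbidden induced subgraphs and \textsc{Odd Cycle Transversal}, as well as finite unions and intersections of all these target classes.

In Section~\ref{sec:tame}, we prove that excluding a vertex-minor gives a tame class. We use the disentangling lemma of~\cite{GKMW} to build a long homogeneous sequence around a well-linked set, and we reroute the vertex-minor within this sequence. No structure theorem is needed.

The rest of the paper deals with an arbitrary tame class. The central step, in Section~\ref{sec:critical}, passes from solutions of size one to solutions of size $k$: the union of all minimal solutions of size at most $k$ contains no large well-linked set. This is similar in spirit to the tree-width reduction of Marx, O'Sullivan, and Razgon~\cite{MOR} for separators. In Section~\ref{sec:rule}, it yields an irrelevant vertex rule in the sense of~\cite{RS13}.

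We can apply that rule efficiently only to graphs of bounded rank-width. Our algorithm, given in Section~\ref{sec:total}, therefore maintains an induced subgraph of bounded rank-width. It samples solutions of this subgraph, tests them on the input graph, and absorbs obstructions to those that fail. With high probability, each round halves the number of candidates.

Testing a candidate is the recognition problem for $\cC$. For vertex-minors this problem was raised by Oum~\cite{Oum17}; see~\cite{BGMMW} for recent related work. We need it only as a subroutine, and to keep the paper self-contained we derive a randomized recognition algorithm from tameness in Section~\ref{sec:recognition}. Section~\ref{sec:conclusion} gives further tame classes and discusses the limits of the method.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and have no loops or parallel edges. A class is \emph{hereditary} if it is closed under isomorphism and induced subgraphs, and we assume that it contains the graph with no vertices. All vectors and matrices are over $\F=\mathrm{GF}(2)$, and $e_v$ denotes a unit vector. We write $A_G$ for the adjacency matrix of $G$. For a matrix $A$, the submatrix with rows $S$ and columns $T$ is $A[S,T]$, and $A[S]:=A[S,S]$.

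Given a hereditary class $\cC$, a set $S\subseteq V(G)$ is a \emph{modulator} of $G$ if $G-S\in\cC$. A vertex is \emph{$k$-critical} if it lies in an inclusion-minimal modulator of size at most $k$.

\subsection{Cut-rank and well-linked sets}

The \emph{cut-rank} of $Z\subseteq V(G)$ is
\[\rho_G(Z):=\rank A_G[Z,V(G)\setminus Z].\]
This function is symmetric and submodular~\cite{OS}. For every $S\subseteq V(G)$, we have
\[\rho_{G-S}(Z\setminus S)\le\rho_G(Z)\le\rho_{G-S}(Z\setminus S)+\abs{S}.\]
The \emph{rank-width} of $G$ is the branch-width of $\rho_G$. Deleting a vertex never increases it, and decreases it by at most one. Note that a subset of a well-linked set is well-linked.

\begin{THM}[Oum and Seymour~\cite{OS}]\label{thm:os}
A graph with no well-linked set of size $w$ has rank-width at most $w$. A graph with a well-linked set of size $w\ge2$ has rank-width at least $w/3$.
\end{THM}

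A set $X\subseteq V(G)$ is \emph{$(d,c)$-unbreakable} if $\min\{\abs{X\cap Z},\abs{X\setminus Z}\}\le d$ whenever $\rho_G(Z)\le c$. For a non-decreasing function $g$ with positive integer values, $X$ is \emph{$g$-unbreakable} if it is $(g(c),c)$-unbreakable for all $c\ge0$. The next lemma is a version of the usual argument with the matroid of a tangle~\cite{RS10}.

\begin{LEM}\label{lem:unbreakable}
Let $d,w\ge1$, and let $X$ be a $(d,2w)$-unbreakable set in $G$ with $\abs{X}>3d$. Every $Q\subseteq V(G)$ either contains a well-linked set of size $w$, or is contained in a set $Z$ with $\rho(Z)\le2w$ and $\abs{Z\cap X}\le d$. In particular, $X$ contains a well-linked set of size $w$.
\end{LEM}
\begin{proof}
Call $Z$ \emph{small} if $\rho(Z)\le 2w$ and $\abs{Z\cap X}\le d$. Choose a maximal $W\subseteq Q$ such that $\abs{W}\le w$ and $\abs{Z\cap W}\le\rho(Z)$ for all small $Z$. Every cut of rank at most $2w$ has a small side, so $W$ is well-linked. We may thus assume $\abs{W}<w$.

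Call a small set $Z$ \emph{tight} if $\abs{Z\cap W}=\rho(Z)$. Let $Z$ and $Z'$ be tight. Then $\rho(Z\cap Z')\le\rho(Z)+\rho(Z')\le2w$, so $Z\cap Z'$ is small. Submodularity now gives $\rho(Z\cup Z')\le\abs{(Z\cup Z')\cap W}$. More than $d$ vertices of $X$ lie outside $Z\cup Z'$, so $Z\cup Z'$ is small, and hence tight. For $v\in W$ the set $\{v\}$ is tight, and every $v\in Q\setminus W$ lies in a tight set by the maximality of $W$. The union of all tight sets is therefore a small set containing $Q$.
\end{proof}

\begin{COR}\label{cor:delete}
Let $w\ge 1$, and let $W$ be well-linked in $G$ with $\abs{W}>6w+4c$. If $\rho_G(Z)\le c$ and $\abs{Z\cap W}\le c$, then $W\setminus Z$ contains a set of size $w$ that is well-linked in $G-Z$.
\end{COR}
\begin{proof}
For $Z'\subseteq V(G)\setminus Z$ we have $\rho_G(Z')\le\rho_{G-Z}(Z')+c$. So $W\setminus Z$ is $(2w+c,2w)$-unbreakable in $G-Z$, and Lemma~\ref{lem:unbreakable} applies.
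\end{proof}

\subsection{Vertex-minors}

\emph{Local complementation} at $v$ complements the subgraph induced by the neighbors of $v$. Two graphs are \emph{locally equivalent} if they differ by a sequence of local complementations, and in that case they have the same cut-rank function~\cite{Oum05}. A \emph{vertex-minor} of $G$ is an induced subgraph of a graph locally equivalent to $G$.

Let $L(G):=\{(\xi,A_G\xi):\xi\in\F^{V(G)}\}$. The \emph{entry at $v$} of a vector $(\xi,\eta)$ is $(\xi_v,\eta_v)\in\F^2$. The space $\F^2$ has three one-dimensional subspaces, which we call \emph{lines}. They are given by $\xi_v=0$, by $\eta_v=0$, and by $\eta_v=\xi_v$. A direct computation shows that local complementation at $v$ acts on $L(G)$ as follows. The entry at $v$ becomes $(\xi_v+\eta_v,\eta_v)$, the entry at each neighbor $u$ becomes $(\xi_u,\xi_u+\eta_u)$, and the other entries do not change.

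\begin{THM}[Bouchet~\cite{Bouchet}; see also~\cite{VDD}]\label{thm:bouchet}
Two graphs $G$ and $G'$ on the same vertex set are locally equivalent if and only if $L(G')$ is obtained from $L(G)$ by applying, at each vertex, some invertible linear map of $\F^2$.
\end{THM}

For $R\subseteq V(G)$, an \emph{$R$-model} in $G$ is a family $(\zeta^r)_{r\in R}$ of vectors in $L(G)$ such that
\begin{itemize}
\item $\zeta^r$ has the same entries as $(e_r,A_Ge_r)$ at all vertices of $R$, and
\item at each vertex outside $R$, the entries of all the vectors $\zeta^r$ lie on a common line.
\end{itemize}

\begin{LEM}\label{lem:model}
Let $G'$ be locally equivalent to $G$, let $R\subseteq V(G)$, and let $v\notin R$. Suppose that for each of the three lines there is an $R$-model in $G'$ whose entries at $v$ lie on that line. Then $G'[R]$ is a vertex-minor of $G-v$.
\end{LEM}
\begin{proof}
Carry the three models to $L(G)$ by Theorem~\ref{thm:bouchet}. In one of them, all vectors now satisfy $\xi_v=0$. Dropping their entries at $v$ gives vectors of $L(G-v)$.

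We remove the other vertices $u\notin R$ one at a time. If $u$ is isolated, then dropping the entry at $u$ gives vectors in the space of the smaller graph. Otherwise, local complementations at $u$ and at a neighbor of $u$ can move the line at $u$ to $\xi_u=0$, after which we delete $u$ as before.

We end with a vertex-minor $H'$ of $G-v$ on the vertex set $R$. The space $L(H')$ contains the image of $L(G'[R])$ under invertible maps at the vertices. Both spaces have dimension $\abs{R}$, so $H'$ is locally equivalent to $G'[R]$ by Theorem~\ref{thm:bouchet}.
\end{proof}

We use the following part of the disentangling lemma.

\begin{THM}[Geelen, Kwon, McCarty, and Wollan~{\cite[Lemma 4.3]{GKMW}}]\label{thm:disentangle}
For every $q$ there is $m$ with the following property. Let $S$ and $T$ be disjoint vertex sets of $G$ such that $\rank A_G[S,T]<q$, and $\rho_G(Z)\ge m$ whenever $S\subseteq Z\subseteq V(G)\setminus T$. Then there are a graph $G'$ locally equivalent to $G$ with $G'[S\cup T]=G[S\cup T]$, and $q$-element sets $U,U'\subseteq V(G)\setminus(S\cup T)$, such that
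\begin{enumerate}[(1)]
\item $\rank A_{G'}[S,U]=\rank A_{G'}[U',T]=q$, and
\item either $U=U'$, or $U\cap U'=\emptyset$ and $\rank A_{G'}[U,U']=q$.
\end{enumerate}
\end{THM}

Two sequences $x_1,\ldots,x_t$ and $y_1,\ldots,y_t$ of distinct vertices are \emph{coupled} if the adjacency of $x_i$ and $y_j$ depends only on which of $i<j$, $i=j$, $i>j$ holds, and is not the same in all three cases. This property survives passing to a subset of the indices.

\begin{THM}[Ding, Oporowski, Oxley, and Vertigan~\cite{DOOV}; see~{\cite[Section 5]{GKMW}}]\label{thm:doov}
For every $t$ there is $q$ with the following property. If $X$ and $Y$ are disjoint vertex sets, $X$ is linearly ordered, and $\rank A_G[X,Y]\ge q$, then some increasing sequence of length $t$ in $X$ is coupled with a sequence in $Y$.
\end{THM}

\subsection{CMSO-definable classes}

\begin{THM}[Courcelle and Oum~\cite{CO}]\label{thm:co}
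For every graph $H$, the class of graphs with no vertex-minor isomorphic to $H$ is CMSO-definable.
\end{THM}

An \emph{$s$-piece} is a graph $P$ with a labeling $\ell:V(P)\to\F^s$. For $s$-pieces $P$ and $Q$, the graph $P\oplus Q$ is their disjoint union together with all edges $uv$ such that $u\in V(P)$, $v\in V(Q)$, and $\ell(u)\cdot\ell(v)=1$. If $\rho_G(Z)\le s$, then $G=P\oplus Q$ for some $s$-pieces with $V(P)=Z$. Given $\cC$, two $s$-pieces $P$ and $P'$ are \emph{equivalent} if $P\oplus Q\in\cC\Leftrightarrow P'\oplus Q\in\cC$ for all $s$-pieces $Q$.

The operation $\oplus$ is a disjoint union followed by a quantifier-free definition of edges. So the composition theorem for CMSO gives the following.

\begin{THM}[see~\cite{CE}]\label{thm:finiteindex}
If $\cC$ is CMSO-definable, then for each $s$ there are finitely many equivalence classes of $s$-pieces.
\end{THM}

We also use the counting version of model checking.

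\begin{THM}[\cite{OS,CMR01}; see also~\cite{CE}]\label{thm:count}
Fix a CMSO formula $\varphi(S)$ on vertex-colored graphs. Given such a graph with $n$ vertices and rank-width $r$, one can compute in time $f(r)n^{\mathcal{O}(1)}$, for every $j$, the number of $j$-element sets $S$ satisfying $\varphi$.
\end{THM}

\section{Excluding a vertex-minor gives a tame class}\label{sec:tame}

The goal of this section is the following.

\begin{THM}\label{thm:tame}
For every graph $H$, the class $\cC$ of graphs with no vertex-minor isomorphic to $H$ is tame.
\end{THM}

Throughout the section, suppose that $\cC$ is not tame. A \emph{presentation} consists of a graph $G\notin\cC$, a well-linked set $W$ of apexes of $G$, a graph $G'$ locally equivalent to $G$, and a set $R$ such that $G'[R]$ is isomorphic to $H$. We identify $R$ with $V(H)$. By assumption, there are presentations with $W$ arbitrarily large. Note that $W$ is also well-linked in $G'$.

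\subsection{Persistent patterns}

A \emph{pattern} consists of a finite set $X$, a non-empty set of \emph{roots} in $X$, and matrices $\alpha,\beta\in\F^{X\times X}$ and $\lambda\in\F^{R\times X}$, where $\alpha$ is symmetric with zero diagonal. A \emph{realization of length $t$} is a presentation together with disjoint copies $X_1,\ldots,X_t$ of $X$ in $V(G)\setminus R$, called \emph{cells}, with the following properties. All copies of roots lie in $W$. Moreover, writing $x_i$ for the copy of $x$ in $X_i$, we have
\[A_{G'}(x_i,y_i)=\alpha(x,y),\qquad A_{G'}(x_i,y_j)=\beta(x,y),\qquad A_{G'}(r,x_i)=\lambda(r,x)\]
for all $x,y\in X$, all $r\in R$, and all $i<j$. A pattern is \emph{persistent} if it has realizations of every length. By Ramsey's theorem, some pattern with one element is persistent.

Given a pattern, let
\[M:=\alpha+\beta\qquad\text{and}\qquad B:=M+M^{T}=\beta+\beta^{T}.\]
Distinct $x,y\in X$ are joined by a \emph{plain link} if $M(x,y)=M(y,x)=1$, and by a \emph{skew link} if $B(x,y)=1$. Thus they are joined by a link unless $\alpha(x,y)=\beta(x,y)=\beta(y,x)$. The pattern is \emph{connected} if its links form a connected graph on $X$.

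The way we couple sequences in the next proof follows the construction of augmentations in~\cite{GKMW}.

\begin{LEM}\label{lem:double}
For every connected persistent pattern on a set $X$, there is a connected persistent pattern containing two disjoint copies of $X$ such that
\begin{enumerate}[(1)]
\item each copy has the same roots, columns of $\lambda$, plain links, and skew links as $X$, and
\item no link joins the two copies.
\end{enumerate}
\end{LEM}
\begin{proof}
Fix $t\ge2$. Choose $q>\abs{X}$ large enough for the Ramsey arguments below, and let $m$ be given by Theorem~\ref{thm:disentangle}. Take a realization of length $2m$, and let
\[S:=R\cup X_1\cup\cdots\cup X_m,\qquad T:=X_{m+1}\cup\cdots\cup X_{2m}.\]
The matrix $A_{G'}[S,T]$ has at most $\abs{X}$ distinct columns. Each of $S$ and $T$ contains at least $m$ vertices of $W$. So Theorem~\ref{thm:disentangle} applies to $G'$. We replace $G'$ with the graph it provides, which leaves the realization intact, and obtain sets $U$ and $U'$.

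For some $x\in X$, the matrix between $U$ and the copies of $x$ in $S$ has rank at least $(q-\abs{R})/\abs{X}$. By Theorem~\ref{thm:doov}, a long sequence $(s_i)$ of these copies is coupled with a sequence $(u_i)$ in $U$. If $U=U'$, then let $u_i':=u_i$. Otherwise the rows $u_i$ of $A_{G'}[U,U']$ are independent. So, after passing to a subset of the indices, $(u_i)$ is coupled with a sequence $(u'_i)$ in $U'$. Likewise, the rows $u'_i$ of $A_{G'}[U',T]$ are independent. After passing to a further subset, $(u'_i)$ is coupled with a sequence $(s'_i)$ in $T$ consisting of copies of a single element of $X$.

The $i$-th new cell consists of $u_i$, $u'_i$, and the two old cells containing $s_i$ and $s'_i$. The new cells are pairwise disjoint. By Ramsey's theorem, $t$ of them realize a pattern on at most $2\abs{X}+2$ elements.

On each copy of $X$, this pattern has the old $\alpha$ and $\lambda$, and it has either the old $\beta$ or its transpose. This gives (1). The adjacency between a copy of $x$ in $S$ and a copy of $y$ in $T$ is always the old $\beta(x,y)$, which gives (2). Each coupled pair of sequences yields a link, so the new pattern is connected. Only finitely many patterns can arise, and therefore one of them arises for infinitely many $t$.
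\end{proof}

\subsection{Rerouting in a persistent pattern}

Fix a persistent pattern. We identify each $x\in X$ with its unit vector in $\F^X$, and we consider the alternating form $\langle p,q\rangle:=p^TBq$.

A \emph{move} is a pair $(Y,D)$, where $Y\subseteq X$ satisfies $B[Y]=0$, and $D$ is a diagonal matrix such that $M[Y]+D$ is nonsingular. The \emph{matrix of the move} is the $X\times X$ matrix $N$ obtained by padding $(M[Y]+D)^{-1}$ with zeros. It is symmetric, and $NBN=0$. It follows that $I+NB$ is an involution preserving $\langle\cdot,\cdot\rangle$. Let $\Gamma$ be the group generated by these involutions. For each $x\in X$ there is a move with $Y=\{x\}$, and its involution is the \emph{transvection} $p\mapsto p+\langle x,p\rangle x$.

We perform a sequence of moves in consecutive cells, and then undo it in later cells. This extends the cancellation of two vertices with equal neighborhoods in $R$, which is used in~\cite{GO,GKMW}.

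\begin{LEM}\label{lem:reroute}
Let $a$ be a root of a persistent pattern. Then
\begin{enumerate}[(1)]
\item $a$ is incident with no plain link, and
\item $\lambda\gamma a\neq0$ for every $\gamma\in\Gamma$.
\end{enumerate}
\end{LEM}
\begin{proof}
Consider any moves with matrices $N_1,\ldots,N_t$, and a realization of length $2t+1$. Assign the $i$-th move to the cells $i$ and $2t+2-i$, so that $N_{2t+2-i}:=N_i$, and put $N_{t+1}:=0$. For $r\in R$, let $f_1\in\F^X$ be the row $r$ of $\lambda$, written as a column, and define
\[\xi_i:=N_if_i,\qquad f_{i+1}:=f_i+B\xi_i\qquad(1\le i\le 2t+1).\]
Since $N_iBN_i=0$, we have $N_if_{i+1}=\xi_i$ and $f_{i+1}+B\xi_i=f_i$. So the second half of the sequence retraces the first. In particular, $\xi_{2t+2-i}=\xi_i$ and $\sum_i\xi_i=0$.

Let $\xi^r\in\F^{V(G)}$ be $e_r$ on $R$, be $\xi_i$ on $X_i$ for each $i$, and be zero elsewhere. Let $\eta^r:=A_{G'}\xi^r$. On $R$, the vector $\eta^r$ agrees with $A_{G'}e_r$, because $\lambda\sum_i\xi_i=0$. On $X_i$, it equals
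\[f_1+\alpha\xi_i+\beta\sum_{j>i}\xi_j+\beta^T\sum_{j<i}\xi_j
=f_1+M\xi_i+B\sum_{j<i}\xi_j=f_i+M\xi_i.\]
Hence, if $(Y,D)$ is the move of cell $i$ and $x\in Y$, then $\eta^r(x_i)=D(x,x)\,\xi^r(x_i)$. At every other vertex outside $R$, the vector $\xi^r$ is zero. These conditions specify lines that do not depend on $r$. So the vectors $(\xi^r,\eta^r)$ form an $R$-model in $G'$.

(1) Suppose that $ay$ is a plain link. Let $Y:=\{a,y\}$ and $D(y,y):=M(y,y)$. Then $(Y,D)$ is a move for both values of $D(a,a)$. Taking $t=1$, we obtain models whose entries at the first copy of $a$ lie on the line $\eta=0$ and on the line $\eta=\xi$, respectively. The model $(e_r,A_{G'}e_r)_{r\in R}$ gives the line $\xi=0$. By Lemma~\ref{lem:model}, this copy of $a$ is not an apex of $G$, a contradiction.

(2) Write $\gamma=(I+N_1B)\cdots(I+N_tB)$. On the middle cell, $\xi^r$ is zero and $\eta^r$ equals $f_{t+1}=\gamma^Tf_1$. If $\lambda\gamma a=0$, then all entries of the model at the middle copy of $a$ are $(0,0)$. They lie on all three lines, so Lemma~\ref{lem:model} again gives a contradiction.
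\end{proof}

\subsection{Proof of Theorem~\ref{thm:tame}}

It remains to find a vector of the kernel of $\lambda$ in the orbit of a root. Orbits of transvection groups are a classical subject~\cite{Janssen}, but a direct argument suffices here.

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Apply Lemma~\ref{lem:double} to a one-element persistent pattern. In the resulting pattern, a root $a$ is linked to some $b$, and this link is skew by Lemma~\ref{lem:reroute}. Further applications of Lemma~\ref{lem:double} give a connected persistent pattern containing disjoint pairs $(a_0,b_0),\ldots,(a_h,b_h)$, with $h>2^{\abs{R}}$, such that
\begin{itemize}
\item each $a_i$ is a root, and $\langle a_i,b_i\rangle=1$,
\item no link joins two different pairs, and
\item $\lambda a_i$ and $\lambda b_i$ do not depend on $i$.
\end{itemize}
From now on, subscripts refer to these pairs rather than to cells. Let $\Omega$ be the orbit of $a_0$ under $\Gamma$.

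\begin{CLAIM}\label{clm:skew}
If $p,q\in\Omega$ and $\langle p,q\rangle=1$, then $\lambda p\ne\lambda q$.
\end{CLAIM}
\begin{proofofclaim}
The transvection along $q$ is conjugate to the transvection along $a_0$ by an element of $\Gamma$, so it belongs to $\Gamma$. Thus $p+q\in\Omega$, and Lemma~\ref{lem:reroute} gives $\lambda(p+q)\neq0$.
\end{proofofclaim}

\begin{CLAIM}\label{clm:path}
For each $i\ge1$, there is $p\in\Omega$ with $\langle p,a_0\rangle=\langle p,a_i\rangle=1$.
\end{CLAIM}
\begin{proofofclaim}
Take a shortest path of links from $a_0$ to $a_i$. It has an internal vertex, and its first and last links are skew. Cut its interior at the skew links, obtaining consecutive subpaths $Y_1,\ldots,Y_s$. Since the path is induced, $B[Y_j]=0$, and off the diagonal $M[Y_j]$ is the adjacency matrix of a path.

Choose a diagonal matrix $D_j$ so that the first row of $M[Y_j]+D_j$ has sum $1$ and the other rows have sum $0$. Reading the rows from the last to the second shows that a vector in the kernel is constant, and the first row then shows that it is zero. So $(Y_j,D_j)$ is a move. Its matrix $N_j$ maps the first vertex of $Y_j$ to $\sum_{y\in Y_j}y$.

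Let $p_0:=a_0$ and $p_j:=p_{j-1}+\sum_{y\in Y_j}y$. On $Y_j$, the vector $Bp_{j-1}$ is non-zero exactly at the first vertex. Hence $p_j=(I+N_jB)p_{j-1}\in\Omega$ for all $j$, and $p_s$ is as required.
\end{proofofclaim}

Let $\Pi_i$ be the span of $a_i$ and $b_i$. These planes are non-degenerate and mutually orthogonal, so
\[\F^X=\Pi_0\oplus\cdots\oplus\Pi_h\oplus\Pi^\perp,\]
where $\Pi^\perp$ is orthogonal to all of them. The transvections along $a_i$ and $b_i$ generate a group that is transitive on the non-zero vectors of $\Pi_i$ and fixes the other summands. So in a vector of $\Omega$, any non-zero component in a plane may be replaced by any other non-zero vector of that plane.

Suppose that some vector of $\Omega$ has non-zero components in three planes $\Pi_i,\Pi_j,\Pi_l$. Replace these components once by $(a_i,\,b_j,\,a_l+b_l)$ and once by $(b_i,\,a_j+b_j,\,a_l)$. The two resulting vectors have the same image under $\lambda$, and their product is $1+1+1=1$. This contradicts Claim~\ref{clm:skew}.

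Consequently, the vector given by Claim~\ref{clm:path} has non-zero components in $\Pi_0$ and $\Pi_i$, and in no other plane. So for each $i\ge1$ there is $q_i\in\Pi^\perp$ such that
\[u_i:=a_0+a_i+q_i\qquad\text{and}\qquad u'_i:=b_0+b_i+q_i\]
belong to $\Omega$. Both have image $\lambda q_i$. Since $h>2^{\abs{R}}$, there are $i\ne j$ with $\lambda q_i=\lambda q_j$. Now
\[\langle u_i,u_j\rangle=\langle q_i,q_j\rangle\qquad\text{and}\qquad\langle u_i,u'_j\rangle=1+\langle q_i,q_j\rangle.\]
One of these products is $1$, contradicting Claim~\ref{clm:skew}.
\end{proof}

\section{Bounding well-linked sets of critical vertices}\label{sec:critical}

Until the end of the proof of Theorem~\ref{thm:meta}, we fix a tame CMSO-definable hereditary class $\cC$ and an integer $w$ witnessing its tameness. All constants may depend on $\cC$. This section extends tameness from apexes to critical vertices.

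\begin{THM}\label{thm:critical}
For every $k$ there is an integer $w_k$ such that no graph has a well-linked set of $w_k$ vertices that are all $k$-critical.
\end{THM}

It is tempting to delete all but one vertex from each of many modulators, so that the remaining vertices become apexes. The difficulty is that these deletions may destroy their connectivity. We show that enough connectivity survives if we delete from only a sparse random subfamily.

\subsection{Cuts of small rank on a set of apexes}

A family of sets \emph{shatters} $X$ if every subset of $X$ has the form $Z\cap X$ with $Z$ in the family.

\begin{LEM}\label{lem:vc}
For every $c$ there is $d\ge1$ such that, in a graph $G\notin\cC$, the sets of cut-rank at most $c$ shatter no set of $d$ apexes.
\end{LEM}
\begin{proof}
Let $b$ be the total number of equivalence classes of $s$-pieces with $s\le c$, and let $m:=b+c+2$. Suppose that a set $X$ of $d$ apexes is shattered. For $J\subseteq X$, let
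\[\kappa(J):=\min\{\rho(Z):Z\cap X=J\}\le c.\]
If $d$ is large, then the multidimensional Hales--Jewett theorem~\cite{GRS} gives an integer $s$ and disjoint sets $J_0,J_1,\ldots,J_m\subseteq X$, with $J_1,\ldots,J_m$ non-empty, such that
\[\kappa\Bigl(J_0\cup\bigcup_{i\in I}J_i\Bigr)=s\qquad\text{for all }I\subseteq\{1,\ldots,m\}.\]
Let $\mathcal{L}$ be the family of sets $Z$ such that $\rho(Z)=s$ and $Z\cap X$ is one of these unions. By submodularity, $\mathcal{L}$ is closed under union and intersection. For $1\le i\le m$, choose $Z_i\in\mathcal{L}$ with $Z_i\cap X=J_0\cup J_i$. Put
\[Z_0:=\bigcup_{1\le i<j\le m}(Z_i\cap Z_j)\qquad\text{and}\qquad V_i:=Z_i\setminus Z_0.\]
The sets $V_i$ are disjoint, $V_i$ contains $J_i$, and the union of $Z_0$ with any collection of the sets $V_i$ has cut-rank $s$.

Write $A:=A_G$. Choose a nonsingular $s\times s$ submatrix $A[S,T]$ with $S\subseteq Z_0$ and $T\cap Z_0=\emptyset$. After renumbering, $T$ is disjoint from $V_1,\ldots,V_b$. For $0\le j\le b$, let $U_j:=Z_0\cup V_1\cup\cdots\cup V_j$. The matrix of the cut at $U_j$ has rank $s$ and contains $A[S,T]$. Therefore
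\[A(u,v)=A[u,T]\,A[S,T]^{-1}A[S,v]\qquad\text{for all }u\in U_j\text{ and }v\notin U_j.\]
Let $P_j$ be $G[U_j]$ with the labels $A[u,T]A[S,T]^{-1}$, and let $Q_j$ be $G-U_j$ with the labels $A[S,v]$. Then $P_j\oplus Q_j=G\notin\cC$. There are $i<j$ such that $P_i$ and $P_j$ are equivalent. Since the labels do not depend on $j$, we get
\[G-(V_{i+1}\cup\cdots\cup V_j)=P_i\oplus Q_j\notin\cC.\]
This is impossible, because $V_j$ contains an apex and $\cC$ is hereditary.
\end{proof}

\begin{LEM}\label{lem:sparse}
Let $c$ and $d$ be as in Lemma~\ref{lem:vc}, and let $K,t\ge1$. Let $X$ be a set of more than $(Kt)^{d+1}$ apexes of a graph $G\notin\cC$. Then $X$ has a $t$-element subset $X'$ such that $\abs{Z\cap X'}\le d$ for every $Z$ with $\rho_G(Z)\le c$ and $\abs{Z\cap X}\le K$.
\end{LEM}
\begin{proof}
Let $m:=\abs{X}$. By the Sauer--Shelah lemma~\cite{Sauer,Shelah}, there are at most $\sum_{i<d}\binom mi\le m^d$ sets of the form $Z\cap X$ with $\rho(Z)\le c$. Choose $X'$ uniformly at random. A fixed set of size at most $K$ contains more than $d$ vertices of $X'$ with probability at most $(Kt/m)^{d+1}$. So $X'$ fails with probability at most $(Kt)^{d+1}/m<1$.
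\end{proof}

\subsection{Disjoint modulators}

\begin{PROP}\label{prop:disjoint}
For every $k$ and $g$ there is an integer $N(k,g)$ with the following property. If $G\notin\cC$, and $S_1,\ldots,S_{N(k,g)}$ are pairwise disjoint sets of size at most $k$ whose union is $g$-unbreakable, then some $S_j$ is not a modulator.
\end{PROP}
\begin{proof}
We use induction on $k$, starting with $N(0,g):=1$. For $k\ge1$, let $c:=2w$ and let $d$ be given by Lemma~\ref{lem:vc}. Put
\[t:=3d+1,\qquad K:=g(c+kt),\qquad m:=(Kt)^{d+1}+1,\qquad g'(x):=g(x+km),\]
and let $N(k,g):=m+N(k-1,g')$. Suppose that every $S_j$ is a modulator. Then $S_j\ne\emptyset$, so we can choose $v_j\in S_j$ and set $S'_j:=S_j\setminus\{v_j\}$.

We first delete $m$ of the sets $S'_j$, one at a time, while staying outside $\cC$. This is possible by the induction hypothesis: after fewer than $m$ such deletions, the union of the remaining sets $S'_j$ is $g'$-unbreakable in the current graph. We obtain a set $J_0$ of $m$ indices such that
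\[G_0:=G-\bigcup_{j\in J_0}S'_j\notin\cC.\]
All vertices of $X:=\{v_j:j\in J_0\}$ are apexes of $G_0$. Apply Lemma~\ref{lem:sparse} to $G_0$ and $X$, and write the resulting set as $X'=\{v_j:j\in J\}$. Now put back the sets $S'_j$ with $j\notin J$, and consider
\[G_1:=G-\bigcup_{j\in J}S'_j.\]
This graph contains $G_0$ as an induced subgraph, so $G_1\notin\cC$. All vertices of $X'$ are apexes of $G_1$.

We show that $X'$ is $(d,c)$-unbreakable in $G_1$. Let $\rho_{G_1}(Z)\le c$. Then $\rho_G(Z)\le c+kt$. Replacing $Z$ by $V(G_1)\setminus Z$ if necessary, we may therefore assume $\abs{Z\cap X}\le K$. The set $Z\cap V(G_0)$ has cut-rank at most $c$ in $G_0$, so the choice of $X'$ gives $\abs{Z\cap X'}\le d$.

By Lemma~\ref{lem:unbreakable}, $X'$ contains a set of size $w$ that is well-linked in $G_1$. This contradicts the tameness of $\cC$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:critical}}

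\begin{proof}[Proof of Theorem~\ref{thm:critical}]
We use induction on $k$. No vertex is $0$-critical, so we take $w_0:=1$. Let $k\ge1$, and let $W$ be a non-empty well-linked set of $k$-critical vertices of $G$. Then $G\notin\cC$. For each $v\in W$, fix a minimal modulator $S_v$ with $v\in S_v$ and $\abs{S_v}\le k$.

\begin{CLAIM}\label{clm:few}
For every $c$ there is $h(c)$, independent of $G$ and $W$, such that each set $Z$ with $\rho(Z)\le c$ and $\abs{Z\cap W}\le c$ meets $S_v$ for at most $h(c)$ vertices $v\in W$.
\end{CLAIM}
\begin{proofofclaim}
Write $G=P\oplus Q$ for $c$-pieces with $V(P)=Z$. Suppose that $Z$ meets sufficiently many of the sets $S_v$. By Theorem~\ref{thm:finiteindex}, there is $W'\subseteq W\setminus Z$ with $\abs{W'}>6w_{k-1}+4k$ such that, for $v\in W'$, the sets $S_v\cap Z$ are non-empty and the pieces $P-(S_v\cap Z)$ are all equivalent.

Fix $u\in W'$ and let $G^*:=G-(S_u\cap Z)$. For all $v\in W'$ and $T\subseteq V(Q)$, the equivalence gives
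\[G^*-T\in\cC\quad\Longleftrightarrow\quad G-((S_v\cap Z)\cup T)\in\cC.\]
So $S_v\setminus Z$ is a minimal modulator of $G^*$. It contains $v$ and has size at most $k-1$. Thus all vertices of $W'$ are $(k-1)$-critical in $G^*$. By Corollary~\ref{cor:delete}, applied to $W'$ and $S_u\cap Z$, some $w_{k-1}$ of them form a well-linked set in $G^*$. This contradicts the induction hypothesis.
\end{proofofclaim}

We may take $h$ to be positive and non-decreasing. Applied to singletons, Claim~\ref{clm:few} shows that every vertex lies in $S_v$ for at most $h(1)$ choices of $v$. Hence we can greedily choose at least $\abs{W}/(kh(1))$ pairwise disjoint sets $S_v$.

Since $W$ is well-linked, every cut of rank at most $c$ has a side with at most $c$ vertices of $W$. By Claim~\ref{clm:few}, that side contains at most $kh(c)$ vertices of the chosen sets. So their union is $g$-unbreakable for $g:=kh$. Proposition~\ref{prop:disjoint} now gives $\abs{W}<kh(1)N(k,g)$, and we take this bound as $w_k$.
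\end{proof}

\section{Irrelevant Vertex Reduction Rule}\label{sec:rule}

Let $(G,k)$ be an instance with $n$ vertices. For $U\subseteq V(G)$, define
\[\cS(U):=\{S\subseteq V(G):\abs{S}\le k\text{ and }G[U\setminus S]\in\cC\}.\]
Thus $\cS(V(G))$ is the set of solutions, and $\cS(U')\subseteq\cS(U)$ whenever $U\subseteq U'$. In this section, we show how to add a set $Y$ to $U$ while keeping the rank-width bounded.

\begin{RRULE}\label{rrule:irrelevant}
If $v\in U\setminus Y$ is not $(k+1)$-critical in $G[U]$, then remove $v$ from $U$.
\end{RRULE}

\begin{LEM}\label{lem:safe}
Reduction Rule~\ref{rrule:irrelevant} does not change $\cS(U)$.
\end{LEM}
\begin{proof}
Let $S\in\cS(U\setminus\{v\})$. Then $(S\cap U)\cup\{v\}$ is a modulator of $G[U]$ of size at most $k+1$. A minimal modulator inside it avoids $v$, and so is a subset of $S$. Hence $S\in\cS(U)$. The other inclusion was noted above.
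\end{proof}

Starting from $U=V(G)$ and $Y=\emptyset$, exhaustive application of the rule leaves a graph whose vertices are all $(k+1)$-critical. By Theorems~\ref{thm:os} and~\ref{thm:critical}, we obtain the following.

\begin{COR}\label{cor:reduction}
For every $k$, every graph $G$ has an induced subgraph of rank-width at most $w_{k+1}$ with the same minimal modulators of size at most $k$ as $G$.
\end{COR}

This argument does not find the subgraph efficiently, because testing for a critical vertex in $G$ is itself a deletion problem. The following version is algorithmic.

\begin{PROP}\label{prop:merge}
There are integers $r_k$ and an algorithm with the following behavior. The input is $(G,k)$ together with sets $U$ and $Y$ such that $G[U]$ has rank-width at most $r_k$ and $G[Y]$ has rank-width at most $w$. In time $f(k)n^{\mathcal{O}(1)}$, the algorithm computes a set $U'$ such that $G[U']$ has rank-width at most $r_k$ and $\cS(U')\subseteq\cS(U)\cap\cS(Y)$.
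\end{PROP}
\begin{proof}
Let $c:=2w_{k+1}$ and $r_k:=6(3w+1)+4c+1$. We first show that for any set $U$ to which Reduction Rule~\ref{rrule:irrelevant} does not apply, $G[U]$ has rank-width at most $r_k$.

Otherwise, $G[U]$ has a well-linked set $W$ of size $r_k$, and $W$ is $(c,c)$-unbreakable. All vertices of $U\setminus Y$ are $(k+1)$-critical in $G[U]$. By Theorem~\ref{thm:critical} and Lemma~\ref{lem:unbreakable}, they lie in a set $Z\subseteq U$ with $\rho_{G[U]}(Z)\le c$ and $\abs{Z\cap W}\le c$. By Corollary~\ref{cor:delete}, $G[U\setminus Z]$ has a well-linked set of size $3w+1$, so its rank-width exceeds $w$. This is impossible, since $U\setminus Z\subseteq Y$.

The algorithm adds the vertices of $Y$ to $U$ one at a time, and applies the rule exhaustively after each addition. The rank-width of $G[U]$ never exceeds $r_k+1$. Being a minimal modulator that contains a marked vertex is CMSO-definable, so Theorem~\ref{thm:count} finds the critical vertices within the stated time. By Lemma~\ref{lem:safe}, the family $\cS(U)$ never grows. The final set contains $Y$, which completes the proof.
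\end{proof}

\section{Recognition algorithm}\label{sec:recognition}

This section supplies the subroutine that tests candidate solutions.

\begin{PROP}\label{prop:recognition}
There is a randomized polynomial-time algorithm that accepts every graph in $\cC$, and rejects every other graph with probability at least $\frac12$.
\end{PROP}

We alternate between replacing a piece by a small equivalent one, as in protrusion replacement~\cite{BFLPST}, and deleting a random vertex. The repetitions are arranged as in the minimum cut algorithm of Karger and Stein~\cite{KS}.

\subsection{Types and reducible sets}

Fix $j$ with $2^j\ge2wj+2$, and let $r:=2wj$. All pieces in this section are $s$-pieces with $s\le r$. An $s$-piece is \emph{spanning} if its labels span $\F^s$. For each $s$, fix a finite list $\mathcal{Q}_s$ with one spanning piece from each equivalence class that contains such a piece. The \emph{type} of an $s$-piece $P$ is
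\[\type(P):=\{Q\in\mathcal{Q}_s:P\oplus Q\notin\cC\}.\]
It determines whether $P\oplus Q\in\cC$ for every spanning $Q$. In particular, the type of a graph, viewed as a $0$-piece, determines whether it belongs to $\cC$. Fix a \emph{representative} of each type that occurs, and let $q\ge1$ bound their numbers of vertices. These finite data are built into the algorithm.

For $Z\subseteq V(P)$, let $C_Z$ be the matrix $A_P[Z,V(P)\setminus Z]$ extended by $s$ columns holding the labels of $Z$. For every spanning $Q$, we have $\rank C_Z=\rho_{P\oplus Q}(Z)$. Call $Z$ \emph{reducible} if $\abs{Z}\ge2q$ and $\rank C_Z\le r$.

For a reducible set $Z$, write $C_Z=C_1C_2$, where $C_2$ has independent rows. Let $P_Z$ be the piece on $P[Z]$ whose labels are the rows of $C_1$. To \emph{replace} $Z$ by a piece $P'$ with the same label space, we substitute $P'$ for $P[Z]$. The adjacency of a new vertex to $V(P)\setminus Z$, and its label in $P$, are obtained by multiplying its label in $P'$ by $C_2$.

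If $Q$ is spanning, then there is a spanning piece $Q'$ such that $P\oplus Q=P_Z\oplus Q'$, and the replacement turns this graph into $P'\oplus Q'$. So if $\type(P')\subseteq\type(P_Z)$, then the new type of $P$ is contained in the old one. If $\type(P')=\type(P_Z)$, then the type of $P$ is unchanged.

\begin{LEM}\label{lem:find}
A smallest reducible set, if one exists, can be found in polynomial time.
\end{LEM}
\begin{proof}
Fix a spanning $Q$. Consider all disjoint $S,T\subseteq V(P)$ with $2q\le\abs{S}\le2q+r$ and $\abs{T}\le r$. For each pair, use submodular function minimization~\cite{Schrijver} to compute the unique minimal minimizer of $\rho_{P\oplus Q}(Z)$ subject to $S\subseteq Z\subseteq V(P)\setminus T$.

Let $Z_0$ be a smallest reducible set, and take a largest nonsingular submatrix of its cut in $P\oplus Q$. For some choice with $S\subseteq Z_0$ and $T\cap Z_0=\emptyset$, the set $S$ contains its rows and $T\cup V(Q)$ contains its columns. For this choice, $Z_0$ is a minimizer. So the computed set is a reducible subset of $Z_0$, and hence equals $Z_0$.
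\end{proof}

Since $\cC$ is hereditary, $\type(P-v)\subseteq\type(P)$ for every vertex $v$. Call $v$ \emph{sensitive} if the inclusion is strict.

\begin{LEM}\label{lem:sensitive}
There is a constant $a\ge1$ such that every piece $P$ with more than $a$ sensitive vertices has a reducible set of size at most $\abs{V(P)}/2$.
\end{LEM}
\begin{proof}
Let $a:=4q\cdot 3^j\max_s\abs{\mathcal{Q}_s}$. For some $Q\in\mathcal{Q}_s$, the graph $G:=P\oplus Q$ is not in $\cC$ and has a set $X\subseteq V(P)$ of at least $4q\cdot3^j$ apexes.

By tameness and Lemma~\ref{lem:unbreakable}, every $X'\subseteq X$ with $\abs{X'}\ge4$ is split by a cut of rank at most $2w$ into two parts of size at least $\abs{X'}/3$. Splitting recursively to depth $j$ gives a partition of $V(G)$ into $2^j$ sets $Z_i$. Each contains at least $2q$ vertices of $X$. Each is an intersection of $j$ sets of cut-rank at most $2w$, so $\rho(Z_i)\le r$.

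Let $V:=V(P)$, so that $\rho(V)\le r$. If $t$ of the sets $Z_i$ satisfy $\rho(V\cup Z_i)<\rho(V)$, then by submodularity, adding all of them to $V$ lowers its cut-rank by at least $t$. Thus $t\le r$. Since $2^j\ge r+2$, at least two indices $i$ satisfy $\rho(V\cup Z_i)\ge\rho(V)$. For these, submodularity gives $\rho(V\cap Z_i)\le\rho(Z_i)\le r$. We have found two disjoint reducible sets, and the smaller one is as required.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:recognition}}

\begin{proof}[Proof of Proposition~\ref{prop:recognition}]
We describe a recursive procedure that takes a piece $P$ with $n$ vertices and returns a representative. Its type is always contained in $\type(P)$, and equals $\type(P)$ with probability at least $\frac12$. Among several outputs for the same piece, the \emph{best} is one whose type has the most elements. It is correct as soon as one of the outputs is correct.

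If $n\le4a$, we look up the answer in a table. Otherwise, we return the best output of $b:=\lceil2\exp(4a)\rceil$ independent trials. A trial starts from $P$, and repeats the following as long as the current piece has more than $n/2$ vertices.
\begin{enumerate}[(1)]
\item If there is a reducible set $Z$ with $\abs{Z}\le n/2$, then call the procedure $\lceil\log_2(2n/\abs{Z})\rceil$ times on $P_Z$, and replace $Z$ by the best output.
\item Otherwise, delete a uniformly random vertex.
\end{enumerate}
The trial ends with one recursive call on the remaining piece. No step can enlarge the type.

Give a step of kind (1) the weight $\delta:=\abs{Z}/2$, and a step of kind (2) the weight $\delta:=1$. Each step reduces the number of vertices by at least its weight, so the total weight is at most $n$. Given the history so far, a step of kind (1) changes the type with probability at most $\abs{Z}/(2n)$. By Lemma~\ref{lem:sensitive}, a step of kind (2) changes it with probability at most $2a/n$. Both bounds are at most $\min\{\frac12,2a\delta/n\}$, so the step preserves the type with probability at least $\exp(-4a\delta/n)$. Hence a trial succeeds with probability at least $\frac12\exp(-4a)$, and the procedure succeeds with probability at least $\frac12$.

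Let $T(n)$ be the worst-case running time on pieces with at most $n$ vertices. By Lemma~\ref{lem:find}, there is a polynomial $p$ such that a trial takes time at most
\[p(n)+T(n/2)+\sum_i\frac{2n}{n_i}\,T(n_i),\]
where the $n_i$ are the sizes of the replaced sets. We have $n_i\le n/2$ and $\sum_in_i\le2n$. If $T(x)\le Cx^e$ for $x\le n/2$, where $e\ge2$, then the last two terms add up to at most $17\cdot2^{-e}Cn^e$. Choosing $e\ge\deg p$ with $2^e\ge34b$, and then choosing $C$ large, we obtain $T(n)\le Cn^e$ by induction.

Finally, we run the procedure on the input graph as a $0$-piece, and accept if the output belongs to $\cC$.
\end{proof}

\section{Fixed-parameter algorithm for \texorpdfstring{$\mathcal{F}$}{F}-Vertex-Minor Deletion}\label{sec:total}

We now prove the two main theorems. The sampling scheme is modeled on Clarkson's algorithm for linear programming~\cite{Clarkson}, and its analysis is the union bound known as Occam's razor~\cite{BEHW}. As usual, the algorithm may draw uniformly random integers.

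\begin{proof}[Proof of Theorem~\ref{thm:meta}]
Let $(G,k)$ be an instance with $n\ge2$ vertices. Assume for now that all tests of membership in $\cC$ are answered correctly.

We maintain a set $U\subseteq V(G)$ such that $G[U]$ has rank-width at most $r_k$, starting with $U=\emptyset$. The family $\cS(U)$ always contains all solutions. We can count its members by applying Theorem~\ref{thm:count} to $G[U]$, with the vertices outside $U$ added as isolated vertices of a special color. With two more colors, we can count the members that contain or avoid prescribed vertices. So we can also sample uniformly from $\cS(U)$, deciding on one vertex at a time.

A \emph{round} consists of the following steps.
\begin{enumerate}[(1)]
\item If $\cS(U)=\emptyset$, then answer \NO. Otherwise, draw $S_1,\ldots,S_{3n}$ independently and uniformly from $\cS(U)$.
\item If $G-S_i\in\cC$ for some $i$, then answer \YES\ and return $S_i$.
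\item For each $i$, delete vertices greedily to find a minimal set $Y_i\subseteq V(G)\setminus S_i$ with $G[Y_i]\notin\cC$.
\item For $i=1,\ldots,3n$, replace $U$ with the set that Proposition~\ref{prop:merge} computes from $U$ and $Y_i$.
\end{enumerate}
If there is no answer after $n+1$ rounds, we answer \NO.

Every vertex of $G[Y_i]$ is an apex of that graph. By tameness and Theorem~\ref{thm:os}, $G[Y_i]$ has rank-width at most $w$. So Proposition~\ref{prop:merge} does apply in step (4).

Suppose that a completed round turns $U$ into $U'$. Then $\cS(U')\subseteq\cS(U)$. Moreover, $\cS(U')$ contains none of the samples, because $S_i\notin\cS(Y_i)$. On the other hand, fix any $U''\subseteq V(G)$ such that $\cS(U'')$ contains more than half of $\cS(U)$. The probability that $\cS(U'')$ contains no sample is less than $2^{-3n}$, and there are at most $2^n$ choices of $U''$. Hence, with probability at least $1-4^{-n}$, the round either gives a correct answer or ends with
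\[\abs{\cS(U')}\le\abs{\cS(U)}/2.\]
Initially $\abs{\cS(U)}\le2^n$, so $n+1$ such halvings leave no candidate. The algorithm therefore errs with probability at most $(n+1)4^{-n}\le\frac3{16}$.

It remains to implement the $\mathcal{O}(n^3)$ membership tests. We repeat the algorithm of Proposition~\ref{prop:recognition} $\mathcal{O}(\log n)$ times for each test, so that all tests are correct with probability at least $\frac78$. To keep the time bound even if a test fails, we check before step (4) that each $G[Y_i]$ has rank-width at most $w$, and stop otherwise. This check takes polynomial time~\cite{CO}. The total error probability is less than $\frac13$, and the running time is $f(k)n^c$ for a constant $c$ depending only on $\cC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cC$ be the class of graphs with no vertex-minor isomorphic to a graph in $\cF$. It is hereditary, and it is CMSO-definable by Theorem~\ref{thm:co}. If $G\notin\cC$, then $G$ has a vertex-minor isomorphic to some $H\in\cF$, and every apex of $G$ for $\cC$ is an apex for the class that excludes only $H$. Since $\cF$ is finite, $\cC$ is tame by Theorem~\ref{thm:tame}. Now Theorem~\ref{thm:meta} applies.
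\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Tameness is often easy to check. By the next proposition, Theorem~\ref{thm:meta} gives randomized versions of the vertex deletion theorems of Cai~\cite{Cai} and of Reed, Smith, and Vetta~\cite{RSV}. It also allows their target classes to be combined with classes that exclude vertex-minors.

\begin{PROP}
The following classes are tame: every class defined by finitely many forbidden induced subgraphs, every hereditary class of bounded rank-width, and the class of bipartite graphs. The union and the intersection of two tame classes are tame.
\end{PROP}
\begin{proof}
In the first case, all apexes lie in any one copy of a forbidden graph. In the second case, a graph with an apex has bounded rank-width, and Theorem~\ref{thm:os} applies.

Suppose that a non-bipartite graph $G$ has six apexes. They lie on an odd cycle $C$, say in the order $v_1,\ldots,v_6$. No path of $G-\{v_1,v_4\}$ joins the two components of $C-\{v_1,v_4\}$, since a minimal such path would give an odd cycle avoiding $v_1$ or $v_4$. So the component of $G-\{v_1,v_4\}$ containing $v_2$, together with $v_1$, has cut-rank at most $2$ and contains exactly three of the six apexes. Hence they do not form a well-linked set.

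Intersections are handled as in the proof of Theorem~\ref{thm:main}. An apex for a union is an apex for one of the two classes, so the sum of their constants witnesses tameness.
\end{proof}

Our algorithm is randomized, and we have no explicit bound on $f$. The exponent $c$ depends on $\cF$, though only through the recognition subroutine. It would be interesting to find a deterministic algorithm with running time $2^{\mathcal{O}(k)}n^{\mathcal{O}(1)}$ for every $\cF$, matching the distance-hereditary case~\cite{EGK}. Section~\ref{sec:tame} uses arbitrary local complementations, so it does not cover forbidden pivot-minors.

Finally, Corollary~\ref{cor:reduction} bounds the rank-width of an equivalent instance, but not its size. We leave open whether the polynomial kernel of Kim and Kwon~\cite{KK} extends to \vmd\ for every finite set $\cF$.

\end{document}
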